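\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dK}{\mathrm{d_K}}
\newcommand{\op}{\mathrm{o}}
\newcommand{\cl}{\mathrm{c}}

\begin{document}

\begin{center}
\large\bf Rigidity of the free additive convolution under random permutations
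\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}

\begin{center}
\begin{minipage}{0.85\textwidth}\footnotesize
{\bf Abstract.} Let $A$ and $B$ be Hermitian $N\times N$ matrices whose powers have constant diagonals, and let $\sigma$ be a uniformly random permutation matrix. We prove that, with overwhelming probability, the number of eigenvalues of $A+\sigma B\sigma^*$ below any energy differs from the prediction of $\mu_A\boxplus\mu_B$ by at most a power of $\log N$. The two spectra are arbitrary, so the estimate holds across the edges, cusps and gaps of a multi-cut convolution. We prove the same estimate for any fixed number of summands and for random lifts of every finite weighted graph. For the counting function, this extends the optimal rigidity theorem of Huang, McKenzie and Yau beyond regular graphs.
\end{minipage}
\end{center}

\vspace{5mm}

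\section{Introduction and statement of results}

The free additive convolution describes the spectrum of a sum of large Hermitian matrices in generic relative position. If $U$ is a Haar unitary matrix, the eigenvalue distribution of $A+UBU^*$ is close to $\mu_A\boxplus\mu_B$ \cite{Voi91}. A local law makes this comparison on intervals that contain few eigenvalues. Following Kargin \cite{Kar}, Bao, Erd\H{o}s and Schnelli obtained the optimal precision in the regular bulk \cite{BES17} and at the outer edges of one-cut measures with power law behavior \cite{BES20}.

These proofs invert the subordination equations, so they require the shape of the convolution to be known in advance. This is one motivation for studying its support. For multi-cut measures, Moreillon and Schnelli \cite{MS} bounded the number of components and found that the subordination functions can diverge. Moreillon \cite{Mor} showed that the density vanishes like a square root or a cubic root. Belinschi, Bercovici and Ho \cite{BBH} extended the bound on the components to all compactly supported measures.

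Freeness also arises from far less randomness. Independent random permutations are asymptotically free \cite{Nica}, and conjugation by a random permutation produces freeness over the diagonal \cite{ACDGM}; see \cite{AF} for related models and \cite{Imb} for a rate of convergence. This setting includes sparse random graphs, where local laws are considerably harder. For random regular graphs of fixed degree, a local law was proved in \cite{BHY,HY}, and Huang, McKenzie and Yau \cite{HMY} proved rigidity with the optimal error $N^{o(1)}$. For lifts of a general graph, the absence of nontrivial outliers is known \cite{BC}, with a polynomial rate \cite{CGTH}. To our knowledge, rigidity on the optimal scale has not been established for such lifts, nor for general sums of permuted matrices.

In this paper we prove it for both models, uniformly in the energy and with a polylogarithmic error. Nothing is assumed about the limiting measure. It may have many components, small gaps, cusps or atoms, and it may depend on $N$.

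The proof reveals the permutations one value at a time. Edges that are not yet revealed are replaced by the boundary condition given by subordination, so that the initial system agrees exactly with the free model. A conservation law then shows that the linearized evolution of the errors does not expand a suitably weighted $\ell^1$ norm. This replaces the stability analysis of the subordination equations, and it is the reason why edges and cusps need no separate treatment.

Several ingredients have predecessors. Boundary conditions taken from the infinite tree appear in \cite{BHY}, and martingales along a flow of deterministic approximations appear in \cite{SW}. The factorization through centered resolvents in Lemma~\ref{lem:sub} goes back to Haagerup and Lehner \cite{Leh}; see \cite{BBGSS} for a related formula on trees. Our spectral parameter is a conformal barycenter in the spirit of \cite{DE}, and we measure errors with Huber's loss function \cite{Hub}.

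\textit{Organization of the paper:} The results are stated below. Section~\ref{sec:prelim} sets up the free model and its subordination function. Section~\ref{sec:explore} defines the exploration of the permutations, and Section~\ref{sec:step} estimates the errors that it produces. The theorems are deduced in Section~\ref{sec:proofs}.

\textit{Notation:} We write $M_N$ for the complex $N\times N$ matrices and $\Tr$ for the unnormalized trace. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. The empirical eigenvalue distribution of $H$ is $\mu_H$, and $\dK$ is the Kolmogorov distance. Logarithms are principal. Constants $C,c>0$ depend only on the number of summands, the size of the base graph, or the integer $k$ of Section~\ref{sec:prelim}. Always $N\ge3$.

\subsection{The results on $A+\sigma B\sigma^*$}

A matrix $X\in M_d\otimes M_N$ with $N\times N$ blocks $X_{ij}$ is called \emph{walk-regular} if every closed product $X_{j_0j_1}X_{j_1j_2}\cdots X_{j_\ell j_0}$ has constant diagonal. For $d=1$ this says that all powers of $X$ have constant diagonal.

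\begin{assumption}\label{ass:sum}
The matrices $A_1,\dots,A_d\in M_N$ are deterministic, Hermitian and walk-regular. The permutation matrices $\sigma_2,\dots,\sigma_d$ are independent and uniformly distributed.
\end{assumption}

Adjacency matrices of vertex-transitive graphs are walk-regular. So are circulant matrices, which realize every spectrum. Assumption~\ref{ass:sum} therefore puts no restriction on the measures $\mu_{A_j}$.

\begin{theorem}\label{thm:sum}
Under Assumption~\ref{ass:sum}, let $H:=A_1+\sum_{j=2}^d\sigma_jA_j\sigma_j^*$. There is a constant $C$, depending only on $d$, such that for all $K\ge C(\log N)^{125}$,
\begin{align}\label{eq:main}
\mathbb{P}\Big(\dK\big(\mu_H,\ \mu_{A_1}\boxplus\cdots\boxplus\mu_{A_d}\big)>\frac KN\Big)\le\exp\big(-K^{1/100}\big).
\end{align}
\end{theorem}

The rate is optimal up to the logarithmic factor, since $\mu_H$ has Kolmogorov distance at least $1/(2N)$ from any atomless measure. We have not tried to optimize the exponents.

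\begin{corollary}\label{cor:rigidity}
Let $d=2$, let $\mu_\alpha,\mu_\beta$ be probability measures on $\mathbb{R}$, and put
\[
\mu:=\mu_\alpha\boxplus\mu_\beta,\qquad K':=K+N\dK(\mu_{A_1},\mu_\alpha)+N\dK(\mu_{A_2},\mu_\beta).
\]
Let $\gamma_s:=\inf\{E:\mu((-\infty,E])\ge s/N\}\in[-\infty,\infty]$, and let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$. Outside the event in \eqref{eq:main}, for all $j$ and all $z$ with $\im z>0$,
\[
\gamma_{j-K'}\le\lambda_j\le\gamma_{j+K'},\qquad \Big|\int_{\mathbb{R}}\frac{(\mu_H-\mu)(\mathrm{d}x)}{x-z}\Big|\le\frac{\pi K'}{N\im z}.
\]
\end{corollary}

\begin{remark}
Let $\mu_\alpha,\mu_\beta$ be multi-cut measures as in \cite{MS}, and let $A_1,A_2$ be circulant matrices with their quantiles as eigenvalues. By \cite{Mor}, the corollary gives the scale $N^{-2/3}$ on the inner side of every edge and the scale $N^{-3/4}$ at every cusp, up to logarithms. It also shows that each gap contains at most $2K'$ eigenvalues. We do not locate these exceptional eigenvalues. Some outliers do occur, for instance the Perron eigenvalue of a regular graph.
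\end{remark}

\subsection{The results on random lifts}

\begin{assumption}\label{ass:lift}
We are given a finite graph on $\{1,\dots,d\}$, with loops and multiple edges allowed. Each edge $\ell$ has an origin $o(\ell)$, a terminus $t(\ell)$, a weight $w_\ell\in\mathbb{C}$, and an independent uniform permutation matrix $\sigma_\ell\in M_N$. The matrix $H_0\in M_d\otimes M_N$ is deterministic, Hermitian and walk-regular.
\end{assumption}

With $E_{ij}$ the matrix units of $M_d$, we set
\begin{align}\label{eq:lift}
H_\sigma:=H_0+\sum_\ell\big(w_\ell\,E_{o(\ell)t(\ell)}\otimes\sigma_\ell+\overline{w_\ell}\,E_{t(\ell)o(\ell)}\otimes\sigma_\ell^*\big).
\end{align}
Let $(\mathcal{M},\tau)$ be a tracial von Neumann algebra containing $M_N$ and Haar unitaries $u_\ell$, with $M_N$ and all the $u_\ell$ freely independent. Define $H_u$ by replacing $\sigma_\ell$ with $u_\ell$, and let $\mu_{H_u}$ be its law with respect to $d^{-1}\Tr\otimes\tau$. If $H_0$ is a potential on the base graph, then $H_\sigma$ is the Jacobi matrix of a random $N$-lift, and $\mu_{H_u}$ is the density of states on the universal cover.

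\begin{theorem}\label{thm:lift}
Under Assumption~\ref{ass:lift} there is a constant $C$, depending only on the numbers of vertices and edges, such that for all $K\ge C(\log N)^{125}$,
\[
\mathbb{P}\Big(\dK\big(\mu_{H_\sigma},\mu_{H_u}\big)>\frac KN\Big)\le\exp\big(-K^{1/100}\big).
\]
\end{theorem}

\begin{remark}
Configuration models are covered as well. Let $A_1,A_2$ be the averaging projections of two partitions of $\{1,\dots,N\}$ into blocks of sizes $d_1$ and $d_2$. Apart from $0$ and $1$, the eigenvalues of $A_1+\sigma A_2\sigma^*$ are $1\pm s/\sqrt{d_1d_2}$, where $s$ runs over the singular values of the biadjacency matrix of the $(d_1,d_2)$-biregular configuration model. The choice $d_2=2$ gives the $d_1$-regular model. There the error $N^{o(1)}$ of \cite{HMY} for the counting function becomes polylogarithmic, although \cite{HMY} also locates the extreme eigenvalues.

Our proof uses that each permutation in \eqref{eq:lift} has a coefficient of rank one. It does not cover arbitrary polynomials in the $\sigma_\ell$.
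\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{M\"obius transformations}

For elements $a,Y$ of a unital $C^*$-algebra with $\|a\|<1$ and $\|Y\|\le1$, put
\begin{align}
\chi_a(Y)&:=a+(1-aa^*)^{1/2}\,Y(1+a^*Y)^{-1}(1-a^*a)^{1/2},\nonumber\\
Y^a&:=\chi_{-a^*}(Y)=-a^*+(1-a^*a)^{1/2}\,Y(1-aY)^{-1}(1-aa^*)^{1/2}.\label{eq:Ya}
\end{align}
We use the following standard facts \cite{Har74,Har79}. The map $\chi_a$ is a biholomorphism of the open unit ball with inverse $\chi_{-a}$. It preserves the closed ball and the unitaries, and it satisfies $\chi_a(Y)^*=\chi_{a^*}(Y^*)$ and
\begin{align}\label{eq:defect}
1-\chi_a(Y)^*\chi_a(Y)=(1-a^*a)^{1/2}(1+Y^*a)^{-1}(1-Y^*Y)(1+a^*Y)^{-1}(1-a^*a)^{1/2}.
\end{align}
The formula $\dist(a,a'):=\operatorname{artanh}\|\chi_{-a}(a')\|$ defines a metric on the open ball, which holomorphic self-maps do not increase. Multiplying out, one finds
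\begin{align}\label{eq:factor}
1-\chi_a(\Delta)Y=(1-aa^*)^{1/2}(1+\Delta a^*)^{-1}(1-\Delta Y^a)(1-aa^*)^{-1/2}(1-aY).
\end{align}

\begin{lemma}\label{lem:rank}
If $Y,Y'$ are matrices of norm less than one and $Y-Y'$ has rank $p$, then
$|\im\Tr\log(1-Y)-\im\Tr\log(1-Y')|\le\pi p$.
\end{lemma}

\begin{proof}
The function $\theta\mapsto\det(1-Y-\theta(Y'-Y))$ is a polynomial of degree at most $p$ without zeros on $[0,1]$. The argument of each linear factor varies by at most $\pi$.
\end{proof}

\subsection{The free model and its subordination function}

Let $k$ be even. We call the indices $1,\dots,k$ \emph{types} and group them into pairs $(j,\bar j)$. Let $\mathcal{S}\subset M_k$ be the algebra of block diagonal matrices with one $2\times2$ block for each pair, and let $\B$ be its open unit ball.

Each pair carries an independent uniform permutation matrix $\sigma$ and a Haar unitary $u$, the latter free from each other and from $M_N$. Put $U_\sigma:=\bigoplus\operatorname{diag}(1,\sigma)$ and $U_u:=\bigoplus\operatorname{diag}(1,u)$. For $S\in\mathcal{S}$ we write $S_\sigma:=U_\sigma^*SU_\sigma$ and $S_u:=U_u^*SU_u$.

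Fix a walk-regular $V\in M_k\otimes M_N$ with $\|V\|<1$. Every element of the algebra generated by $V$ and the diagonal matrices of $M_k$ is again walk-regular. With $v:=U_uVU_u^*$ and $\|S\|\le1$, define
\begin{align}\label{eq:F}
f(S):=(\Tr\otimes\tau)\log(1-Sv),\qquad F(S):=\Tr\log(1-S\,U_\sigma VU_\sigma^*)-Nf(S).
\end{align}
Then $|\im F|\le\pi kN$, and $F$ vanishes on diagonal matrices.

For $a\in\B$, let $f^a$ and $F^a$ be defined with $v^a$ and $(U_\sigma VU_\sigma^*)^a$ in place of $v$ and $U_\sigma VU_\sigma^*$. Taking logarithmic derivatives in \eqref{eq:factor} gives
\begin{align}\label{eq:cocycle}
f(\chi_a(\Delta))=f(a)+f^a(\Delta)-\Tr\log(1+\Delta a^*),\qquad F(\chi_a(\Delta))=F(a)+F^a(\Delta).
\end{align}

Let $\sE$ be the trace-preserving conditional expectation of $M_k\otimes\mathcal{M}$ onto $\mathcal{S}$. The gradient of $f$ is $-m(S)$, where $m(S):=\sE[v(1-Sv)^{-1}]$. Since $\|\sE v^S\|<1$, there is a unique $\Sigma=\Sigma(S)\in\B$ with $\Sigma^S=\sE v^S$. By \eqref{eq:Ya} this means $\Sigma(1-S\Sigma)^{-1}=m(S)$, so $\Sigma=m(1+Sm)^{-1}$ is holomorphic on $\B$. Moreover,
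\begin{align}\label{eq:distSigma}
\|\sE v^S\|=\tanh\dist\big(S,\Sigma(S)^*\big).
\end{align}
The next lemma is the form of analytic subordination that we need.

\begin{lemma}\label{lem:sub}
The matrix $\Sigma(S)$ is diagonal. If $\Sigma(S)=0$ and $D$ is the diagonal part of $S$, then $m(D)=0$ and $f(S)=f(D)$.
\end{lemma}

\begin{proof}
For $S,\Sigma\in\B$ put $T:=(1-S\Sigma)^{-1}S$ and $\mathring v:=v-\Sigma$. Then
\[
\mathring v(1-T\mathring v)^{-1}=(1-\Sigma S)\big[v(1-Sv)^{-1}-\Sigma(1-S\Sigma)^{-1}\big](1-S\Sigma).
\]
Hence $\Sigma=\Sigma(S)$ if and only if $\sE[\mathring v(1-T\mathring v)^{-1}]=0$.

Let $T=T_{\rm d}+T_{\rm o}$ be small, split into its diagonal and off-diagonal parts. For diagonal $\Sigma$, the element $\xi:=\mathring v(1-T_{\rm d}\mathring v)^{-1}$ equals $U_u\Xi U_u^*$ with $\Xi\in M_k\otimes M_N$, and $\sE\xi$ is diagonal. By the implicit function theorem there is a diagonal $\Sigma=\varsigma(T_{\rm d})$ near $\sE v$ with $\sE\xi=0$, that is, with $\tau(\Xi_{jj})=0$ for all $j$.

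We have $\mathring v(1-T\mathring v)^{-1}=\sum_{p\ge0}\xi(T_{\rm o}\xi)^p$. Each remaining entry of $\sE[\xi(T_{\rm o}\xi)^p]$ is a sum of traces of words in which blocks of $\Xi$ alternate with letters $u^{\pm1}$, with at least one such letter. A letter and its inverse can only be separated by a diagonal block $\Xi_{jj}$, which is centered. By freeness all these traces vanish. Therefore
\begin{align}\label{eq:localSigma}
\Sigma(S)=\varsigma(T_{\rm d})\qquad\text{for}\quad S=T\big(1+\varsigma(T_{\rm d})T\big)^{-1}.
\end{align}
These $S$ fill a neighborhood of $0$, so $\Sigma$ is diagonal on $\B$ by analytic continuation.

For a fixed diagonal $\Sigma\in\B$, the map $S\mapsto T$ is a bijection of $\B$ onto
\[
\big\{T\in\mathcal{S}:\ 1+\Sigma T+T^*\Sigma^*-T^*(1-\Sigma^*\Sigma)T>0\big\}.
\]
This set is convex and invariant under $T_{\rm o}\mapsto-T_{\rm o}$. Take $\Sigma=\Sigma(S)$ and $\zeta\in[0,1]$. Replacing $T_{\rm o}$ by $\zeta T_{\rm o}$ then defines a holomorphic self-map $S\mapsto S_\zeta$ of $\B$. By \eqref{eq:localSigma}, $\Sigma(S_\zeta)=\Sigma(S)$ near $0$, and hence everywhere. If $\Sigma(S)=0$, then $S_\zeta=D+\zeta(S-D)$, and $m$ vanishes on this segment.
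\end{proof}

\begin{lemma}\label{lem:gauge}
Let $S\in\B$. There are a walk-regular $V'$ with $\|V'\|<1$ and a point $S'\in\B$ with $\|S'\|=\|\sE v^S\|$, such that the functions associated with $V'$ satisfy $\Sigma'(S')=0$ and $F'(S')=F(S)$.
\end{lemma}

\begin{proof}
Let $\Sigma:=\Sigma(S)$, $a:=\Sigma^*$, $V':=V^a$ and $S':=\chi_{-a}(S)$. Since $a$ is diagonal, $V'$ is walk-regular, its functions are $f^a$ and $F^a$, and $F(a)=0$. Thus $F'(S')=F(S)$ by \eqref{eq:cocycle}. The norm of $S'$ is given by \eqref{eq:distSigma}.

Since $\Sigma^a=0$, formulas \eqref{eq:factor} and \eqref{eq:cocycle} show that $f^a$ differs by a constant from $(f-\Tr\log(1-\,\cdot\,\Sigma))\circ\chi_a$. This function is critical at $S'$ by the definition of $\Sigma$. Hence $\Sigma'(S')=0$.
\end{proof}

\subsection{The choice of the spectral parameter}

Unitaries in $\mathcal{S}$ play the role of real energies. The following point plays the role of $E+\ii\eta$, with $\eta$ adapted to the local density in every direction.

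\begin{lemma}\label{lem:balance}
Let $S_0\in\mathcal{S}$ be unitary and $0<s<1$. There is $a\in\B$ such that the unitary $\Delta_0:=\chi_{-a}(S_0)$ satisfies $\Delta_0\,\sE v^a=-s$.
\end{lemma}

\begin{proof}
Consider on $\B$ the function
\[
\mathcal{F}(S):=2\re f(S)+2s\log|\det(1-SS_0^*)|-(1+s)\log\det(1-S^*S).
\]
Taking $a=S$, $\Delta=-S$ and $Y=S_0^*$ in \eqref{eq:factor} gives $|\det(1-SS_0^*)|\ge2^{-k}\det(1-S^*S)$. Since $f$ is bounded and $s<1$, the function $\mathcal{F}$ tends to $+\infty$ at the boundary. Let $a$ be a minimizer. By \eqref{eq:defect}, \eqref{eq:factor} and \eqref{eq:cocycle},
\[
\mathcal{F}(\chi_a(\Delta))-\mathcal{F}(a)=2\re f^a(\Delta)+2s\log|\det(1-\Delta\Delta_0^*)|-(1+s)\log\det(1-\Delta^*\Delta).
\]
The linear term in $\Delta$ must vanish, which means $\sE v^a+s\Delta_0^*=0$.
\end{proof}

\section{Exploration of the permutations}\label{sec:explore}

Let $q\ge(\log N)^3$ be larger than a constant depending on $k$, and set
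\[
\epsilon:=q^{-2},\qquad R:=q^{40},\qquad n_0:=N-1,\qquad\delta:=qR/n_0.
\]
This section and the next prove the following estimate.

\begin{proposition}\label{prop:core}
If $\delta<1$ and $S\in\B$ satisfies $\|\sE v^S\|^2\le1-\delta$, then
\[
\mathbb{P}\big(|\im F(S)|>CR\big)\le Ce^{-c\sqrt q}.
\]
\end{proposition}

By Lemma~\ref{lem:gauge} we may assume that $\Sigma(S)=0$ and $\|S\|^2\le1-\delta$. Let $D$ be the diagonal part of $S$. Lemma~\ref{lem:sub} and walk-regularity show that \emph{all diagonal entries of $V(1-DV)^{-1}$ vanish}, and that
\begin{align}\label{eq:Fred}
F(S)=\Tr\log(1-S_\sigma V)-\Tr\log(1-DV).
\end{align}
The space $\mathcal{K}^0:=\mathbb{C}^k\otimes\mathbf{1}^\perp$ reduces $S_\sigma$ and $D$. Let $V_0$ be the compression of $V$ to $\mathcal{K}^0$. By Lemma~\ref{lem:rank}, replacing $V$ by $V_0$ changes the imaginary part of \eqref{eq:Fred} by at most $4\pi k$.

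For a pair $(j,\bar j)$, write $B=\big(\begin{smallmatrix}0&\beta\\ \beta'&0\end{smallmatrix}\big)$ for the corresponding block of $S-D$, and put $b_j=b_{\bar j}:=\max(|\beta|,|\beta'|)^2$. The rows and columns of $S$ have squared length at most $1-\delta$, so
\begin{align}\label{eq:Db}
1-|D_j|^2\ge b_j+\delta.
\end{align}
Pairs with $b_j=0$ contribute nothing to $S_\sigma-D$, and we ignore them.

\subsection{Leads and the conservation law}

At every moment, each type $j$ has a set $I_j\subset\{1,\dots,N\}$ of \emph{open leads}. Initially it contains all $N$ points. Put $n_j:=|I_j|-1$. Let $\mathcal{K}_j\subset\mathcal{K}^0$ be the space of functions of type $j$ that are supported on $I_j$ and sum to zero, and let $P_j$ be the projection onto it.

For $z\in I_j$, let $\e_z$ be the normalized projection of the coordinate vector of $z$ onto $\mathcal{K}_j$. These vectors form a regular simplex. In particular, for $z$ uniform in $I_j$,
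\begin{align}\label{eq:frame}
\E\,\e_z=0,\qquad\E\,\e_z\e_z^*=P_j/n_j.
\end{align}

We treat the pairs one after another. The pair $(i,\bar i)$ being treated is called \emph{active}, and we write $n,b$ for $n_i,b_i$ and $P:=P_i+P_{\bar i}$. Its permutation maps $I_{\bar i}$ onto $I_i$.

A \emph{step} reveals leads $x\in I_i$ and $y\in I_{\bar i}$ with $\sigma(y)=x$ and removes them from the open sets. Then $\sigma\e_y=\e_x$, and the new open spaces are the orthogonal complements of $\e_x$ and $\e_y$ in the old ones. Put $J:=(\e_x,\e_y)$. We maintain an operator $S_\star$ on $\mathcal{K}^0$, initially equal to $D$. A step either \emph{glues} the two leads, by adding $JBJ^*$ to $S_\star$, or \emph{drops} them and leaves $S_\star$ unchanged. As soon as $n\le R$, we drop all remaining leads of the pair and activate the next pair. At the end,
\begin{align}\label{eq:finalrank}
\operatorname{rank}(S_\sigma-S_\star)\le\text{the number of dropped leads}.
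\end{align}

Let $G:=V_0(1-S_\star V_0)^{-1}$, and let $W$ be its compression to the open space $\bigoplus_j\mathcal{K}_j$. For any operator $T$ and open leads $z,z'$ we write $T_{zz'}:=\langle\e_z,T\e_{z'}\rangle$. Finally put $r_z:=W_{zz}$.

\begin{lemma}\label{lem:ward}
Let $\mathbf{b}:=\sum_jb_jP_j$. For every open lead $z\in I_j$,
\begin{align}\label{eq:ward}
\delta\|G\e_z\|^2+\|\mathbf{b}^{1/2}W\e_z\|^2\le1+2\re(D_jr_z),
\end{align}
and the same holds with $G^*,W^*$ on the left. Moreover $\|(\mathbf{b}+\delta)^{1/2}W(\mathbf{b}+\delta)^{1/2}\|\le2$.
\end{lemma}

\begin{proof}
The operator $S_\star$ is a direct sum of blocks of $S$ and of scalars $D_j$, and it equals $D$ on the open space. By \eqref{eq:Db}, both $1-S_\star^*S_\star$ and $1-S_\star S_\star^*$ dominate $\delta+\mathbf{b}$. The vector $\psi:=G\e_z$ satisfies $\psi=V_0(\e_z+S_\star\psi)$. Hence
\[
\|\psi\|^2\le1+2\re(D_jr_z)+\|S_\star\psi\|^2,
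\]
which gives \eqref{eq:ward}. The adjoint is treated in the same way. By \eqref{eq:Ya}, the operator $(1-S_\star^*S_\star)^{1/2}G(1-S_\star S_\star^*)^{1/2}=V_0^{S_\star}+S_\star^*$ has norm at most $2$.
\end{proof}

In particular $\|PWP\|\le2/b$, and $b|r_z|\le2$ for active leads.

\subsection{The quantities under control}

We use the weights
\[
\nu_j:=n_jb_j+R,\qquad\lambda_j:=\nu_j/n_j,\qquad\Lambda:=\sum_j\lambda_jP_j,\qquad\omega_z:=\frac{\nu_j}{n_j+1}\quad(z\in I_j).
\]
Then $\sum_z\omega_z\e_z\e_z^*=\Lambda$. For the active types we write $\nu$ and $\lambda$, and we have $b\le\lambda\le2$ and $b/\nu\le1/n$. For types that are still waiting, $\lambda_j\le b_j+\delta$.

Let $\phi(w):=|w|^2$ for $|w|\le1$ and $\phi(w):=2|w|-1$ otherwise. Let $M_j$ and $\rho_j$ be the averages of $r_z$ and $\phi(r_z)$ over $I_j$. Let $P^0$ be the value of $P$ when the current pair was activated. We monitor
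\begin{align*}
X_j&:=\nu_jM_j=\lambda_j\Tr(P_jW),&\Phi&:=\sum_j\nu_j\rho_j=\sum_z\omega_z\phi(r_z),\\
Y_j^\op&:=\frac{\lambda R}{n}\|PWP_j\|_2^2,&Y_j^\cl&:=\frac{\lambda R}{n_0}\|P^0GP_j\|_2^2\qquad(j=i,\bar i).
\end{align*}
The vectors $X$, $Y^\op$ and $Y^\cl$ are measured in the $\ell^1$ norm $|\cdot|$.

The last two quantities compare the size of $G$ on the open leads with its size on all leads of the pair. We will show that $Y^\op$ cannot exceed $Y^\cl$ by much. This lets us use the term $\delta\|G\e_z\|^2$ in \eqref{eq:ward}, which is what carries the argument through edges and cusps, where $b$ is small.

An active lead $z$ is \emph{heavy} if
\begin{align}\label{eq:heavy}
\lambda|r_z|>8\qquad\text{or}\qquad\frac{\lambda R}{n}\big(\|PW\e_z\|^2+\|PW^*\e_z\|^2\big)>q^{28}.
\end{align}
If there is a heavy lead, we make a \emph{forced step}: we reveal its partner and drop both. Otherwise we make a \emph{regular step}, in which $x\in I_i$ is chosen uniformly. Given the past, the unrevealed part of $\sigma$ is uniform. Hence in a regular step $x$ and $y$ are independent and uniform. The rule for gluing is given in Section~\ref{sec:step}.

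We stop the exploration if one of the following bounds fails:
\begin{align}\label{eq:standing}
\begin{gathered}
|X|\le q^{17},\qquad\Phi\le q^{16},\qquad|Y^\op|,|Y^\cl|\le10R,\qquad Y_j^\op\le q^{-1/2}\nu,\\
\text{at most $q^{20}$ forced steps have occurred.}
\end{gathered}
\end{align}

\begin{lemma}\label{lem:initial}
Initially $|X|+\Phi\le C$. Whenever $|X|\le q^{17}$, we have $Y_j^\cl\le2\nu/q$. If moreover the pair has just been activated, then $Y_j^\op=Y_j^\cl\le2R$.
\end{lemma}

\begin{proof}
Extend the initial $G$ by zero to $\mathbb{C}^k\otimes\mathbb{C}^N$. It differs from $V(1-DV)^{-1}$ by an operator of rank at most $2k$. Multiplied on both sides by $(1-D^*D)^{1/2}$, this difference has norm at most $4$ by \eqref{eq:Ya}, and so it has trace norm at most $8k$. Since $V(1-DV)^{-1}$ has zero diagonal, we get $\sum_z\omega_z|r_z|\le C$. The other claims follow by averaging \eqref{eq:ward} over $I_j$, because $|M_j|\le\frac12$ and $\lambda\le b+\delta$ at activation.
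\end{proof}

Put $c_z:=\|\Lambda^{1/2}W\e_z\|^2$ and $c_z':=\|\Lambda^{1/2}W^*\e_z\|^2$.

\begin{lemma}\label{lem:apriori}
Assume \eqref{eq:standing}, and let $z$ be uniform in $I_j$ for an active type $j$. Then
\begin{gather}
|M_j|\le q^{17}/\nu,\qquad\rho_j\le q^{16}/\nu,\qquad\E|r_z|\le2q^{-12},\qquad\|PWP\|_2^2\le n^2/R,\label{eq:apriori}\\
\max(\E c_z,\E c_z')\le1+Cq^{-1/2},\qquad\|\Lambda^{1/2}W\Lambda^{1/2}\|\le2\lambda/b.\label{eq:flux}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:apriori} follow from the definitions and $\E|r_z|\le\sqrt{\rho_j}+\rho_j$. Since $\Lambda\le\mathbf{b}+\delta+(R/n)P$ on the open space, \eqref{eq:ward} gives
\[
\max(\E c_z,\E c_z')\le1+2|M_j|+|Y^\op|/\nu.
\]
The last bound follows from Lemma~\ref{lem:ward} and $\Lambda\le(\lambda/b)(\mathbf{b}+\delta)$.
\end{proof}

It is essential that the leading constant in the first bound of \eqref{eq:flux} is exactly one.

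\section{The errors along the exploration}\label{sec:step}

In this section $\E$ denotes the average over $(x,y)$ in a regular step, given the past. Primes on $X,\Phi,Y,\nu,\lambda$ denote values after the step. Thus $\nu'=\nu-b$ and $\lambda'/\lambda=\frac{\nu'}{\nu}\frac n{n-1}=1+O(1/n)$.

We call $\xi$ a \emph{$(\kappa,\kappa')$-increment} if
\[
|\xi|\le C\kappa,\qquad\E|\xi|^2\le C\kappa^2/n,\qquad|\E\xi|\le C\kappa'/n.
\]
We call a matrix $\mathsf{L}$, determined by the past, \emph{almost contractive} if $\|\mathsf{L}\|\le1+Cq^{-1/2}/n$ and $\|\mathsf{L}-1\|\le C/n$ as an operator on $\ell^1$.

\subsection{Regular steps}

\begin{proposition}\label{prop:step}
Assume \eqref{eq:standing} and that no lead is heavy. There is a rule for gluing such that the leads are dropped with probability at most $Cq^4/n$ and the following holds.
\begin{enumerate}
\item[(i)] The change of $\Tr\log(1-S_\star V_0)$ is a $(1,q^4)$-increment.
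\item[(ii)] $X'=\mathsf{L}X+\xi$, where $\mathsf{L}$ is almost contractive and $\xi$ is a $(q^{14},q^{16})$-increment.
\item[(iii)] $\Phi'\le\Phi+\xi$, where $\xi$ is a $(q^{14},q^{31/2})$-increment.
\item[(iv)] For both $Y=Y^\op$ and $Y=Y^\cl$ we have $Y'=\mathsf{L}_YY+\xi$, where $\xi$ is a $(q^{38},q^{38})$-increment. The matrix $\mathsf{L}_Y$ is almost contractive, has nonnegative entries, and is the same in both cases.
\end{enumerate}
\end{proposition}

\begin{proof}
Every estimate below has a mirror image, obtained by exchanging $(x,i,\beta)$ with $(y,\bar i,\beta')$. We do not repeat these.

\smallskip\noindent\emph{The gluing formulas.} Put
\[
\vartheta:=\sqrt b\,(|W_{xy}|+|W_{yx}|)+b|r_xr_y|,\qquad\mathfrak{d}:=(1-\beta W_{yx})(1-\beta'W_{xy})-\beta\beta'r_xr_y.
\]
We only glue when $\vartheta\le\epsilon$. Gluing adds $\log\mathfrak{d}$ to $\Tr\log(1-S_\star V_0)$, and it replaces $G$ by $G+GJ\Gamma J^*G$, where
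\begin{align}\label{eq:Gamma}
\Gamma=B(1-J^*WJB)^{-1}=\frac1{\mathfrak{d}}\begin{pmatrix}\beta\beta'r_y&\beta(1-\beta'W_{xy})\\ \beta'(1-\beta W_{yx})&\beta\beta'r_x\end{pmatrix}.
\end{align}
A hat denotes the value of a quantity after gluing, but before $x$ and $y$ are removed and the weights are updated. If the leads are dropped, the hat has no effect. From \eqref{eq:Gamma},
\begin{align}\label{eq:hatcol}
\hat G\e_x=\mathfrak{d}^{-1}\big[(1-\beta'W_{xy})G\e_x+\beta'r_xG\e_y\big],\qquad\hat r_x=r_x/\mathfrak{d},
\end{align}
and there is an analogous formula for $\hat G^*\e_x$.

By \eqref{eq:frame} and \eqref{eq:flux}, $\lambda\E|W_{xy}|^2\le C/n$. Distinguishing whether $|r_x|$ and $|r_y|$ exceed one, and using $b|r_z|\le2$, we find $\phi(br_xr_y)\le Cb\,\phi(r_x)\phi(r_y)$. The mean of the right side is at most $Cbq^{32}/\nu^2\le C/n$. Hence
\begin{align}\label{eq:theta}
\E\,\phi(\vartheta)\le C/n,\qquad\mathbb{P}(\vartheta>\epsilon)\le Cq^4/n.
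\end{align}

\smallskip\noindent\emph{The rule.} We say that a variable $\xi$ is of \emph{class} $\mathrm{I}(\kappa)$ if $\E|\xi|\le C\kappa/n$, and of class $\mathrm{II}(\kappa)$ if $\E|\xi|^2\le C\kappa^2/n$. Its \emph{cap} is $q^{-4}\kappa$ in the first case and $\kappa$ in the second. A bounded number of variables are assigned a class below. Those that involve $\Gamma$ are computed as if we glued, and are set to zero when $\vartheta>\epsilon$.

We glue if and only if $\vartheta\le\epsilon$ and none of these variables exceeds its cap in absolute value. Let $\mathbf{g}$ be the indicator of gluing. By Markov's inequality and \eqref{eq:theta},
\[
\E(1-\mathbf{g})\le Cq^4/n,\qquad\E\,\mathbf{g}\vartheta^2\le C/n.
\]
We shall use two consequences.
\begin{enumerate}
\item[(a)] If $\xi$ is of class $\mathrm{I}(\kappa)$, then $O(\mathbf{g}\xi)$ is a $(q^{-2}\kappa,\kappa)$-increment.
\item[(b)] If $\xi$ is of class $\mathrm{II}(\kappa)$, then $\mathbf{g}(1+O(\vartheta))\xi-\E\xi$ is a $(\kappa,q^2\kappa)$-increment. The bound on its mean follows from Cauchy--Schwarz.
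\end{enumerate}

\smallskip\noindent\emph{Proof of} (i). We have $\log\mathfrak{d}=-\beta W_{yx}-\beta'W_{xy}-\beta\beta'r_xr_y+O(\vartheta^2)$. The first two terms are centered by \eqref{eq:frame}. The mean of the third is at most $b|M_iM_{\bar i}|\le1/n$ in absolute value. Dropping changes the mean by at most $\E(1-\mathbf{g})\vartheta\le\E\phi(\vartheta)+\E(1-\mathbf{g})$. This proves (i).

\smallskip\noindent\emph{Linear statistics of the $r_z$.} Let $|\theta_z|\le2$ be determined by the past, and put $T:=W(\sum_z\omega_z\theta_z\e_z\e_z^*)W$. By \eqref{eq:Gamma},
\begin{align}\label{eq:linear}
\sum_z\omega_z\theta_z(\hat r_z-r_z)=\mathbf{g}\big(\Gamma_{12}T_{yx}+\Gamma_{21}T_{xy}+\Gamma_{11}T_{xx}+\Gamma_{22}T_{yy}\big).
\end{align}
Here $\Gamma_{12}=\beta(1+O(\vartheta))$ and $\Gamma_{11}=\beta\beta'r_y(1+O(\vartheta))$.

We have $|T_{yx}|^2\le4c_y'c_x$. By \eqref{eq:flux} we also have $\|PW\Lambda^{1/2}\|^2\le4\lambda/b^2$, so the average of $|T_{yx}|^2$ over $y$ is at most $16\lambda c_x/(nb^2)$. Therefore
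\[
\E|\beta T_{yx}|^2\le C\min\Big(b,\frac{\lambda}{nb}\Big)=\frac Cn\min\Big(nb,1+\frac R{nb}\Big)\le\frac{C\sqrt R}n.
\]
Thus $\beta T_{yx}$ is centered and of class $\mathrm{II}(q^{10})$.

Next, $|T_{xx}|^2\le4c_xc_x'$ and $c_x'\le4\lambda/b^2$. The part of $\beta\beta'r_yT_{xx}$ on $\{|r_y|\le1\}$ therefore has second moment at most $C\lambda\rho_{\bar i}$, and is of class $\mathrm{II}(q^8)$. The part on $\{|r_y|>1\}$ has absolute mean at most $\rho_{\bar i}\,b\,\E|T_{xx}|$, and is of class $\mathrm{I}(q^{16})$.

By (a) and (b), the variable \eqref{eq:linear} is bounded by $Cq^{12}$ and has second moment at most $Cq^{28}/n$. Its mean is
\begin{align}\label{eq:linearmean}
\beta\beta'\big(M_{\bar i}\,\E T_{xx}+M_i\,\E T_{yy}\big)+O\Big(\frac{q^{12}}n+\rho_{\bar i}\,b\,\E|T_{xx}|+\rho_i\,b\,\E|T_{yy}|\Big).
\end{align}

\smallskip\noindent\emph{Proof of} (ii). Apply \eqref{eq:linear} to $T^{(j)}:=\lambda_jWP_jW$. This gives $\hat X_j-X_j$, and the error in \eqref{eq:linearmean} is $O(q^{16}/n)$. For a waiting type, $X_j'=\hat X_j$. For the active type $i$,
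\[
X_i'=\frac{\lambda'}\lambda\big(\hat X_i-\lambda\hat r_x\big),\qquad\frac{\lambda'}\lambda\big(X_i-\lambda\E r_x\big)=\Big(1-\frac b\nu\Big)X_i.
\]
Since $x$ is not heavy, $|\lambda r_x|\le8$ and $\E|\lambda r_x|^2\le C\lambda\rho_i\le Cq^{16}/n$. Moreover $\hat r_x=r_x(1+O(\mathbf{g}\vartheta))$. So $\lambda\hat r_x-\lambda\E r_x$ is a $(q^8,q^8)$-increment. We obtain (ii) with
\[
(\mathsf{L}X)_j:=X_j-\frac b\nu\mathbf{1}_{\{j=i,\bar i\}}X_j+\frac{\beta\beta'}\nu\big(X_{\bar i}\,\E T^{(j)}_{xx}+X_i\,\E T^{(j)}_{yy}\big).
\]
Indeed, $\sum_j|\E T^{(j)}_{xx}|\le\E\sqrt{c_xc_x'}\le1+Cq^{-1/2}$ by \eqref{eq:flux}. Each column of $\mathsf{L}$ therefore has $\ell^1$ norm at most $1+Cq^{-1/2}b/\nu$.

\smallskip\noindent\emph{Proof of} (iii). The function $\phi$ is convex, its gradient $\nabla\phi(w)=2w/\max(1,|w|)$ is $2$-Lipschitz, and $|\nabla\phi|^2\le4\phi$. This gives
\begin{align}\label{eq:phi}
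\begin{gathered}
\phi(h+h')\le\phi(h)+\phi(h')+2|hh'|,\qquad\phi(h+h')\le\big(\sqrt{\phi(h)}+|h'|\big)^2,\\
\phi(ph)\le\max(p,p^2)\,\phi(h)\quad(p\ge0).
\end{gathered}
\end{align}
The remainder $\mathcal{R}(w,h):=\phi(w+h)-\phi(w)-\re(\overline{\nabla\phi(w)}\,h)$ is nonnegative and satisfies
\begin{align}\label{eq:remainder}
\mathcal{R}(w,h)\le C\min\Big(|h|,\frac{|h|^2}{1+|w|}\Big),\qquad\mathcal{R}(w,h)\le(1+C\epsilon)\phi(h)\quad\text{if }|w|\le\epsilon.
\end{align}
For the last bound, $\mathcal{R}(w,h)=|h|^2$ if $|w+h|\le1$. Otherwise $|h|\ge1-\epsilon$ and $\mathcal{R}(w,h)\le\phi(h)+2\epsilon(1+|h|)$.

For an open lead $z$, put
\[
p_z(x):=b|W_{zx}W_{xz}|,\qquad s_z:=b|W_{zx}W_{yz}|^2+b|W_{zy}W_{xz}|^2.
\]
By \eqref{eq:ward}, \eqref{eq:frame} and \eqref{eq:flux},
\begin{align}\label{eq:ps}
\begin{gathered}
p_z(x)\le1+2|r_z|,\qquad\E p_z(x)\le\frac{1+2|r_z|}n,\\
\sum_z\omega_z\E p_z(x)\le(1+Cq^{-1/2})\,b,\qquad\sum_z\frac{\omega_z\E s_z}{1+|r_z|}\le\frac Cn.
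\end{gathered}
\end{align}
The last bound uses the independence of $x$ and $y$ and $b\,\E|W_{yz}|^2\le(1+2|r_z|)/n$. Since $1+2|w|\le C\epsilon^{-2}\phi(w)$ for $|w|>\epsilon$, we also get
\begin{align}\label{eq:bad}
\sum_{z:\,|r_z|>\epsilon}\omega_z\E p_z(x)\le C\epsilon^{-2}\Phi/n\le Cq^{20}/n.
\end{align}

We split $\hat\Phi-\Phi$ into a linear part and the remainder $\sum_z\omega_z\mathcal{R}(r_z,\hat r_z-r_z)$. The linear part is the real part of \eqref{eq:linear} with $\theta_z=\overline{\nabla\phi(r_z)}$. For this choice, \eqref{eq:ps} and \eqref{eq:bad} give $b\,\E|T_{xx}|\le C\epsilon b+Cq^{20}/n$. By \eqref{eq:linearmean} and \eqref{eq:apriori}, the mean of the linear part is $O(q^{15}/n)$.

For the remainder, write $\hat r_z-r_z=h_1+h_2+h_3$, where $h_1$ and $h_2$ come from $\Gamma_{11}$ and $\Gamma_{22}$, and $h_3$ from the other two entries. For $\vartheta\le\epsilon$,
\[
|h_1|\le(1+C\epsilon)\,p_z(x)|r_y|,\qquad|h_2|\le(1+C\epsilon)\,p_z(y)|r_x|,\qquad|h_1h_2|+|h_3|^2\le Cs_z.
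\]
Combining \eqref{eq:phi}, \eqref{eq:remainder} and the first bound in \eqref{eq:ps}, we find
\[
\mathcal{R}(r_z,\hat r_z-r_z)\le\big(1+C\epsilon+C\mathbf{1}_{\{|r_z|>\epsilon\}}\big)\big(p_z(x)\phi(r_y)+p_z(y)\phi(r_x)\big)+\frac{Cs_z}{\epsilon(1+|r_z|)}.
\]
By \eqref{eq:ps} and \eqref{eq:bad}, the remainder is of class $\mathrm{I}(q^{16})$, with mean at most
\begin{align}\label{eq:gain}
b(\rho_i+\rho_{\bar i})+Cq^{31/2}/n.
\end{align}

We now remove $x$ and $y$, keeping the old vectors $\e_z$ for the moment. The contribution of type $i$ to $\Phi$ becomes $\frac{\nu'}n\sum_{z\ne x}\phi(\hat r_z)$. Without hats this variable has mean $\nu'\rho_i=\nu\rho_i-b\rho_i$, which cancels the main term of \eqref{eq:gain}. It deviates from its mean by a $(q^8,0)$-increment, because $\lambda\phi(r_x)\le16$. Restoring the hats adds the gluing contributions just estimated, multiplied by $1+O(1/n)$. It also adds an error $O(\epsilon\lambda\phi(r_x))$ by \eqref{eq:hatcol}, whose mean is $O(q^{14}/n)$.

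It remains to replace $\e_z$, for $z\in I_i\setminus\{x\}$, by the new vector $(1-n^{-2})^{-1/2}(\e_z+\e_x/n)$, and likewise in $I_{\bar i}$. By \eqref{eq:phi} and Cauchy--Schwarz, this increases $\Phi$ by at most
\begin{align}\label{eq:simplex}
C\Big(q^8\sqrt{\mathcal{E}}+\mathcal{E}+\frac{q^{16}}{n^2}\Big),\qquad\mathcal{E}:=\frac\lambda{n^2}\sum_{z=x,y}\big(\|P\hat W\e_z\|^2+\|P\hat W^*\e_z\|^2\big).
\end{align}
By \eqref{eq:hatcol} and $b|r_x|\le2$ we have $\|P\hat W\e_x\|^2\le C\|PW\e_x\|^2+C|r_x|\|PW\e_y\|^2$. Hence $\E\mathcal{E}\le C/n^2$ by \eqref{eq:flux}, and $\mathcal{E}\le C$ because no lead is heavy. So \eqref{eq:simplex} is a $(q^8,q^8)$-increment.

Adding up, $\Phi'-\Phi$ is at most a variable with the size and second moment required in (iii), and with mean at most $Cq^{31/2}/n$. If this mean is negative, we subtract it. This proves (iii).

\smallskip\noindent\emph{Proof of} (iv). Let $\Theta$ be either $(R/n)^{1/2}PWP$ or $(R/n_0)^{1/2}P^0GP$, so that $Y_j=\lambda\|\Theta P_j\|_2^2$. In both cases $\lambda\E\|\Theta\e_x\|^2=Y_i/n\le10R/n$. Also
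\begin{align}\label{eq:colcap}
\lambda\|\Theta\e_x\|^2\le q^{28},
\end{align}
by \eqref{eq:heavy} in the first case, and by \eqref{eq:heavy} and \eqref{eq:ward} in the second. Gluing gives $\hat\Theta=\Theta+\Theta J\Gamma J^*WP$, so
\begin{align}\label{eq:Yglue}
\hat Y_j-Y_j=2\re\Tr(\Gamma J^*TJ)+\lambda\|\Theta J\Gamma J^*WP_j\|_2^2,\qquad T:=\lambda PWP_j\Theta^*\Theta.
\end{align}

We have $\|T\|_1\le10R\|PWP\|$ and $\|PWP\|\le\min(2/b,\,nR^{-1/2})$. Hence $\E|\beta T_{yx}|^2\le b\|T\|_2^2/n^2\le CR^{3/2}/n$. So $\beta T_{yx}$ is centered and of class $\mathrm{II}(q^{30})$. Also $\E|br_yT_{xx}|\le b\,\E|r_y|\,\|T\|_1/n\le Cq^{-12}R/n$, so this term is of class $\mathrm{I}(\epsilon R)$.

The operator in the last term of \eqref{eq:Yglue} is a sum of four operators of rank one, one for each entry of $\Gamma$. The squares of those from $\Gamma_{12}$ and $\Gamma_{21}$ contribute $(1+O(\epsilon))\zeta_j$, where
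\[
\zeta_j:=\lambda|\beta|^2\|\Theta\e_x\|^2\|P_jW^*\e_y\|^2+\lambda|\beta'|^2\|\Theta\e_y\|^2\|P_jW^*\e_x\|^2.
\]
By independence, $\E\zeta_j=(\mathsf{K}Y)_j$, where the matrix $\mathsf{K}$ has nonnegative entries and does not depend on the choice of $\Theta$. By \eqref{eq:flux} its column sums are at most $(1+Cq^{-1/2})b/\nu$. In particular $\zeta_j$ is of class $\mathrm{I}(R)$. Since $b\|PW^*\e_y\|^2\le1+2|r_y|$, the bound \eqref{eq:colcap} gives
\[
\E(1-\mathbf{g})\zeta_j\le Cq^{28}\,\E(1-\mathbf{g})+C(\rho_i+\rho_{\bar i})R/n\le Cq^{32}/n.
\]

The cross term between these two operators has absolute mean at most
\[
\frac{C\lambda b}{n^2}\,\|\Theta^*\Theta\|_2\,\|PWP\|\,\|PWP\|_2\le\frac{C\sqrt R}n.
\]
For $\vartheta\le\epsilon$, the square of the operator from $\Gamma_{11}$ contributes at most
\[
C\lambda b|r_y|^2(1+2|r_x|)\|\Theta\e_x\|^2\le C|r_y|\,\lambda\|\Theta\e_x\|^2,
\]
which has mean $O(q^{-12}R/n)$. The remaining cross terms are bounded using $2st\le\epsilon s^2+\epsilon^{-1}t^2$. Thus the last term of \eqref{eq:Yglue} equals $\zeta_j$ up to a variable of class $\mathrm{I}(\epsilon R)$.

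We now remove $x$ and $y$. Removing the column $\e_x$ subtracts $\lambda\|\hat\Theta\e_x\|^2$ from $\hat Y_i$. By \eqref{eq:hatcol},
\[
\|\hat\Theta\e_x\|^2=(1+O(\epsilon))\|\Theta\e_x\|^2+O\big(\epsilon^{-1}|r_x|\,\|\Theta\e_y\|^2\big).
\]
So we may omit the hat at the price of a variable of class $\mathrm{I}(\epsilon R)$. By \eqref{eq:colcap}, $\lambda\|\Theta\e_x\|^2-Y_i/n$ is a $(q^{34},0)$-increment. The factor $\lambda'/\lambda$ turns $(1-1/n)Y_i$ into $(1-b/\nu)Y_i$.

For $Y^\op$ we also remove two rows. They are treated in the same way, using \eqref{eq:heavy}. Their mean contribution is $Y_j/n$, which the change from $R/n$ to $R/(n-1)$ compensates up to $O(R/n^2)$. The entries removed twice contribute $O\big(\frac Rn\lambda(|r_x|^2+|\hat W_{yx}|^2)\big)$, where $|\hat W_{yx}|\le C|W_{yx}|+C\mathbf{g}\sqrt b|r_xr_y|$. Using $\lambda|r_z|\le8$ and \eqref{eq:heavy}, this is bounded by $Cq^{28}$ and has mean $O(\epsilon R/n)$.

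By (a) and (b), we obtain (iv) with $\mathsf{L}_Y:=1-b/\nu+\mathsf{K}$.
\end{proof}

\subsection{Forced steps}

\begin{lemma}\label{lem:forced}
Assume \eqref{eq:standing}. In a forced step, put $\ell:=\lambda\phi(r_x)+\lambda\phi(r_y)$. Then
\begin{gather*}
\Phi'\le\Phi-\ell/2+Cq^{-12},\qquad|X'-X|+|(Y^\cl)'-Y^\cl|\le C(1+\ell),\qquad(Y^\op_j)'\le Y_j^\op+C.
\end{gather*}
Moreover, either $\ell\ge8$ or $|(Y^\op)'|\le|Y^\op|-q^{28}/4$.
\end{lemma}

\begin{proof}
Here $W$ is only compressed, and the weights change by factors $1+O(1/n)$ with $n>R$. The bound on $\Phi'$ follows from \eqref{eq:simplex}, in which $\mathcal{E}\le C\lambda/R$ by \eqref{eq:apriori}. The bounds on $X$ and $Y^\cl$ follow from \eqref{eq:ward} and $\lambda|r_z|\le2+\lambda\phi(r_z)$. Compression decreases $\|PWP_j\|_2$. The last claim corresponds to the two alternatives in \eqref{eq:heavy}.
\end{proof}

\subsection{Accumulation of the errors}

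We shall use the following observation. Suppose that $Z_{t+1}=\mathsf{L}_tZ_t+\xi_t$, and put $\Xi_t:=\sum_{s<t}\xi_s$. Then $Z_{t+1}-\Xi_{t+1}=\mathsf{L}_t(Z_t-\Xi_t)+(\mathsf{L}_t-1)\Xi_t$. If $\prod_t\max(1,\|\mathsf{L}_t\|)\le C$ and $\sum_t\|\mathsf{L}_t-1\|\le C\log N$, it follows that
\begin{align}\label{eq:duhamel}
|Z_t|\le C|Z_0|+C\log N\,\max_{s\le t}|\Xi_s|.
\end{align}
These hypotheses hold for almost contractive matrices along the exploration, because the sum of $1/n$ over all steps is at most $k\log N\le kq^{1/3}$.

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Freedman's inequality \cite{Fre} states the following. A real martingale with increments bounded by $\kappa$ and total conditional variance at most $\varsigma^2$ ever exceeds $h$ with probability at most $\exp(-h^2/(2\varsigma^2+2\kappa h))$. Hence, outside an event of probability $Ce^{-c\sqrt q}$, all partial sums of a sequence of $(\kappa,\kappa')$-increments are bounded by
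\begin{align}\label{eq:sums}
C\big(\kappa\sqrt q+\kappa'\log N\big).
\end{align}
We apply this, up to the stopping time, to the increments of Proposition~\ref{prop:step}. We also apply it to $1-\mathbf{g}$, which is a $(q^2,q^4)$-increment. We claim that on the resulting event the exploration never stops. Suppose that \eqref{eq:standing} has held before each step so far. We check that it holds after the last one.

By Lemma~\ref{lem:initial}, Proposition~\ref{prop:step}(iii) and Lemma~\ref{lem:forced},
\begin{align}\label{eq:Phiclosed}
\Phi+\frac12\sum_{\text{forced}}\ell\le Cq^{31/2}\log N\le q^{16}.
\end{align}
Dropping a finished pair only decreases $\Phi$.

Next, sum Proposition~\ref{prop:step}(iv) over the steps of one pair, and use Lemma~\ref{lem:forced} and \eqref{eq:Phiclosed} for the forced steps. Let $\mathcal{N}$ be the number of its forced steps with $\ell<8$. For $Y=Y^\op$ we get
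\[
|Y|+\tfrac14q^{28}\mathcal{N}\le4R+CRq^{-1/2}\log N+Cq^{77/2}\le5R.
\]
In the same way $|Y^\cl|\le5R$. Thus $\mathcal{N}\le20q^{12}$. Together with \eqref{eq:Phiclosed}, this bounds the total number of forced steps by $Cq^{16}<q^{20}$.

For $X$ we use \eqref{eq:duhamel}. In forced steps we take $\mathsf{L}_t=1$, and at the end of a pair we take a coordinate projection. The partial sums of the errors are at most $Cq^{16}\log N$, so $|X|\le Cq^{16}(\log N)^2\le q^{17}$.

Finally, $Z:=Y^\op-Y^\cl$ vanishes when a pair is activated, and satisfies $Z'\le\mathsf{L}_YZ+\xi$ coordinatewise, with $\mathsf{L}_Y=1$ in forced steps. The partial sums of these $\xi$ are at most $Cq^{77/2}$. Since $\mathsf{L}_Y$ has nonnegative entries, $Z$ is dominated by the solution of the corresponding equation. By \eqref{eq:duhamel} and Lemma~\ref{lem:initial},
\[
Y_j^\op\le2\nu/q+Cq^{77/2}\log N\le q^{-1/2}\nu.
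\]
Lemma~\ref{lem:initial} also gives the required bounds when a new pair is activated. This proves the claim.

The exploration therefore runs to its end. By Proposition~\ref{prop:step}(i) and \eqref{eq:sums},
\[
\big|\Tr\log(1-S_\star V_0)-\Tr\log(1-DV_0)\big|\le Cq^5.
\]
At most $C(q^5+q^{16}+R)$ leads were dropped. The proposition follows from \eqref{eq:Fred}, \eqref{eq:finalrank} and Lemma~\ref{lem:rank}.
\end{proof}

\section{Proofs of Theorems \ref{thm:sum} and \ref{thm:lift}}\label{sec:proofs}

For a Hermitian matrix $h$ put $\sig h:=\Tr\operatorname{sgn}(h)$. For a self-adjoint matrix over $\mathcal{M}$ put $\sig h:=(\Tr\otimes\tau)\operatorname{sgn}(h)$. In both cases the signature is additive under direct sums and invariant under congruence. Consequently, the signature of a block matrix is the signature of an invertible diagonal block plus that of its Schur complement. We keep the parameters of Section~\ref{sec:explore}.

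\begin{proposition}\label{prop:signature}
Let $A\in M_k\otimes M_N$ be Hermitian and walk-regular, and let $Z\in\mathcal{S}$ be Hermitian. Then
\[
\mathbb{P}\Big(\big|\sig(Z_\sigma-A)-N\sig(Z_u-A)\big|>Cq^{41}\Big)\le CNe^{-c\sqrt q}.
\]
\end{proposition}

\begin{proof}
If $9\delta\ge1$ the claim is trivial, so assume $9\delta<1$. Fix $\eta>0$, and put
\[
A_\eta:=A-\ii\eta,\qquad V:=(A_\eta+\ii)(A_\eta-\ii)^{-1},\qquad S_0:=(Z-\ii)(Z+\ii)^{-1}.
\]
Then $V$ is walk-regular with $\|V\|<1$, and $S_0$ is unitary. We have
\[
1-(S_0)_\sigma V=-2\ii\,(Z_\sigma+\ii)^{-1}(Z_\sigma-A_\eta)(A_\eta-\ii)^{-1},
\]
and likewise with $u$. It follows that
\begin{align}\label{eq:cayley}
F(S_0)=\Tr\log(Z_\sigma-A+\ii\eta)-N(\Tr\otimes\tau)\log(Z_u-A+\ii\eta).
\end{align}
Indeed, both sides extend holomorphically to $\im Z>0$, have the same derivative, and vanish at $Z=\ii$.

Let $a$ and $\Delta_0$ be given by Lemma~\ref{lem:balance} with $s:=\sqrt{1-9\delta}$. Put $h(w):=F(\chi_a(w\Delta_0))$ for $|w|\le1$, so that $h(1)=F(S_0)$.

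Let $|w|=\frac12$ and $a':=\chi_a(w\Delta_0)$. Then $\dist(a,a')=\frac12\log3$. Since $\Sigma$ is holomorphic,
\[
\dist\big(a',\Sigma(a')^*\big)\le\dist\big(a,\Sigma(a)^*\big)+\log3.
\]
By \eqref{eq:distSigma} this gives $1-\|\sE v^{a'}\|^2\ge(1-s^2)/9=\delta$, so Proposition~\ref{prop:core} applies at $a'$.

Let $\mathcal{I}$ be the average of $|\im h|$ over the circle $|w|=\frac12$. Since $|\im h|\le\pi kN$, Fubini's theorem and Markov's inequality give $\mathcal{I}\le CR$ outside an event of probability $CNe^{-c\sqrt q}$. Furthermore $|\im h(0)|\le\mathcal{I}$ and $|h'(0)|\le4\mathcal{I}$.

Put $\mathcal{Y}:=-\Delta_0(U_\sigma VU_\sigma^*)^a$ and $\mathfrak{y}:=-\Delta_0v^a$. These are strict contractions, and $(\Tr\otimes\tau)\mathfrak{y}=ks$. By \eqref{eq:cocycle},
\[
h(1)-h(0)=\Tr\log(1+\mathcal{Y})-N(\Tr\otimes\tau)\log(1+\mathfrak{y}),\qquad h'(0)=\Tr\mathcal{Y}-kNs.
\]

For a state $\varphi$ and a strict contraction $Y$, Herglotz's theorem gives a probability measure on the unit circle, with bounded density, whose moments are $\varphi(Y^p)$, $p\ge0$. Integrating the inequality $\frac12|\theta-\sin\theta|\le1-\cos\theta$, valid for $|\theta|\le\pi$, against this measure yields
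\[
\big|\im\varphi(\log(1+Y))-\tfrac12\im\varphi(Y)\big|\le1-\re\varphi(Y).
\]
We apply this to $\mathcal{Y}$ and to $\mathfrak{y}$, with the normalized traces, and obtain
\[
|\im F(S_0)|\le|\im h(0)|+\tfrac32|h'(0)|+2kN(1-s)\le Cq^{41}.
\]
The probability bound does not depend on $\eta$. As $\eta\searrow0$, we have $\im\log(t+\ii\eta)\to\frac\pi2(1-\operatorname{sgn}t)$ for real $t$. The claim follows from \eqref{eq:cayley} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
For each edge $\ell$ we introduce a pair of new types. Let $I$ be the scalar matrix with $d$ rows whose two columns for this pair are $w_\ell$ times the $o(\ell)$-th coordinate vector, and the $t(\ell)$-th coordinate vector. Put $Q_\sigma:=\bigoplus_\ell\big(\begin{smallmatrix}0&\sigma_\ell\\ \sigma_\ell^*&0\end{smallmatrix}\big)$. This matrix is its own inverse and has signature zero, and $H_\sigma=H_0+IQ_\sigma I^*$. Hence
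\[
\sig H_\sigma=\sig\begin{pmatrix}H_0&I\\ I^*&-Q_\sigma\end{pmatrix},
\]
and the same holds with $u$.

Pair each of the $d$ original types with one more type, whose rows and columns are zero. The matrix on the right then has the form $Z_\sigma-A$ of Proposition~\ref{prop:signature}. Each new type is attached to at most one original type, by a scalar block, so $A$ is walk-regular. Therefore
\begin{align}\label{eq:sigH}
\mathbb{P}\big(|\sig H_\sigma-N\sig H_u|>Cq^{41}\big)\le CNe^{-c\sqrt q}.
\end{align}

Apply this to $H_0-E$, and take one-sided limits in $E$. For each fixed $E$, the measures $\mu_{H_\sigma}$ and $\mu_{H_u}$ agree on $(-\infty,E]$ and on $(-\infty,E)$ up to $Cq^{41}/N$, outside an event of probability $CNe^{-c\sqrt q}$. We take a union bound over the $N$-quantiles of $\mu_{H_u}$ and use monotonicity in between. This gives
\[
\mathbb{P}\big(\dK(\mu_{H_\sigma},\mu_{H_u})>Cq^{41}/N\big)\le CN^2e^{-c\sqrt q}.
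\]
Choose $q$ so that $Cq^{41}=K$. If the constant in the theorem is large enough, then $q$ is admissible and the right side is at most $\exp(-K^{1/100})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Take
\[
H_0:=(A_1-E)\oplus\bigoplus_{j=2}^d\begin{pmatrix}A_j&-1\\-1&0\end{pmatrix}.
\]
This matrix is walk-regular, since a closed product of its blocks involves only one $A_j$. Join the first vertex to the second vertex of the $j$-th block by an edge of weight one carrying $\sigma_j$.

Each of these blocks has signature zero and inverse $\big(\begin{smallmatrix}0&-1\\-1&-A_j\end{smallmatrix}\big)$. Taking Schur complements, we find
\[
\sig H_\sigma=\sig(H-E),\qquad\sig H_u=\sig\Big(A_1+\sum_{j=2}^du_jA_ju_j^*-E\Big).
\]
The elements $A_1,u_2A_2u_2^*,\dots,u_dA_du_d^*$ are freely independent, so their sum has law $\mu_{A_1}\boxplus\cdots\boxplus\mu_{A_d}$. We conclude from \eqref{eq:sigH} as in the previous proof.
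\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigidity}]
By \cite[Proposition 4.13]{BV}, any probability measures on $\mathbb{R}$ satisfy
\[
\dK(\mu_1\boxplus\mu_2,\mu_1'\boxplus\mu_2')\le\dK(\mu_1,\mu_1')+\dK(\mu_2,\mu_2').
\]
Hence $\dK(\mu_H,\mu)\le K'/N$. The bounds on $\lambda_j$ follow by evaluating the distribution functions at $\lambda_j$ and at $\gamma_{j+K'}$. The bound on the Cauchy--Stieltjes transforms follows by integrating by parts, since $\int_{\mathbb{R}}|x-z|^{-2}\,\mathrm{d}x=\pi/\im z$.
\end{proof}

\end{document}
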